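\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\operatorname{\mathbf E}}
\newcommand{\ud}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\KL}[2]{\mathcal{KL}(#1\,\|\,#2)}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\Vol}{\operatorname{Vol}_d}
\let\phi\varphi

\title{\Large\bfseries Majorizing Measures for Arbitrary Random Vectors via Moment Measures, the Wills Functional, and Brunn--Minkowski Stability}
\author{Claude}
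\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a lower bound of majorizing measures type for the linear process generated by an arbitrary centered random vector $X$ in $\R^d$. The constants are absolute, and only integrability is assumed. By a theorem of Cordero-Erausquin and Klartag, $X$ is distributed as $\nabla\phi(Y)$, where $Y$ has a log-concave density $e^{-\phi}$. We show that $200X$ dominates, in the convex order, every random vector whose log-Laplace transform is at most the Cram\'er transform of the symmetrization of $Y$. We also construct a corresponding majorizing measure for every finite index set.

For Gaussian $Y$ this is Talagrand's sub-Gaussian comparison theorem, and for Laplace $Y$ it yields the Bernoulli theorem of Bednorz and Lata{\l}a. Neither result is used in the proof. The same argument bounds from below the first mixed volume with respect to any convex body. Our main tool is a dimension-free stability estimate for the entropic Brunn--Minkowski inequality.
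\end{abstract}

\tableofcontents

\section{Introduction}

For a centered random vector $X$ in $\R^d$ and a bounded set $T\subset\R^d$, let
\[
w_X(T)=\E\sup_{t\in T}\,\ip tX .
\]
When $X$ is a standard Gaussian vector $g$, this is the Gaussian width $w(T)$. Upper bounds on $w_X(T)$ follow from tail estimates and chaining, for any distribution. Lower bounds are harder, and have been obtained one class of distributions at a time. Talagrand~\cite{Tal87,Tal21} proved that $w(T)\asymp\gamma_2(T)$, where $\gamma_2$ is the generic chaining functional. Bednorz and Lata{\l}a~\cite{BL14} treated independent signs. Recent work covers independent coordinates with log-concave tails~\cite{HWW26,Rad26} and unconditional log-concave vectors~\cite{BMM26,Unc26}.

Pathak and Zhivotovskiy~\cite{PZ26a} decompose $w(T)$ across the noise levels of the Gaussian sequence model. They derive Sudakov's minoration from Fano's inequality and McMullen's bound on the Wills functional, and suggest such arguments as a route to non-Gaussian processes. Building on~\cite{Liu25,Zad26}, they later proved that $w_X(T)\gtrsim\gamma_2(T)$ if the relative entropy between translates of $X$ grows at most quadratically~\cite{PZ26b}. That hypothesis forces $X$ to have a positive density on $\R^d$.

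Here we carry out this program for every distribution. In the Gaussian sequence model, $g$ is both the noise and the score of the noise. For general $X$ we keep the second role and change the noise. Cordero-Erausquin and Klartag~\cite{CK15} proved that every centered, nondegenerate $X$ can be written in law as
\begin{equation}\label{eq:score}
X=\nabla\phi(Y),\qquad\text{where $\phi$ is convex and $Y$ has density $e^{-\phi}$.}
\end{equation}
With $Y'$ an independent copy of $Y$, define
\begin{equation}\label{eq:cost}
\Lambda(z)=\log\E e^{\ip z{Y-Y'}},\qquad
\Lambda^*(t)=\sup_{z\in\R^d}\big\{\ip tz-\Lambda(z)\big\}.
\end{equation}
Our main result, Theorem~\ref{thm:domination}, states that for every random vector $Z$,
\[
\log\E e^{\ip tZ}\le\Lambda^*(t)\ \text{ for all }t
\qquad\Longrightarrow\qquad
\E f(Z)\le\E f(200X)\ \text{ for all convex }f .
\]
Thus a condition on one-dimensional marginals controls all suprema. Theorem~\ref{thm:majorizing} is a dual statement, which provides a majorizing measure for each finite index set.

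The proof combines two ingredients.
\begin{itemize}
\item \textbf{A McMullen inequality for general noise.}
Adding a signal $s\theta$ to $Y$, with $\theta\in T$, increases the entropy by at most $s\,w_X(T)$, however the two are coupled. Consequently, the deficits in the entropic Brunn--Minkowski inequality along a geometric sequence of scales $s$, weighted by $1/s$, have sum $O(w_X(T))$. This replaces the integral decomposition of~\cite{PZ26a}.
\item \textbf{Stability after conditioning.}
If two random vectors have deficit $\delta$, then their fluctuations are comparable after conditioning on $O(\delta)$ nats of information. We use an interpolation and resampling argument from Zhang's proof of the weak and strong moments conjecture~\cite{Zha26}, where the resampling is credited to~\cite{HWW26}. The new step is a variational choice of the conditioning. It removes the additive loss in that argument, and this is what allows us to sum over all scales.
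\end{itemize}

Section~\ref{sec:examples} develops two kinds of consequences.
\begin{itemize}
\item \textbf{Mixed volumes.}
The Gaussian width is a multiple of the mixed volume $V(B_2^d,\dots,B_2^d,T)$. We obtain a majorizing measure bound with an arbitrary convex body in place of the ball.
\item \textbf{A common source for the Gaussian and Bernoulli theorems.}
The choice $\phi(y)=\|y\|_2^2/2$ gives Talagrand's comparison theorem, in the convex-order form of van Handel~\cite{vH25}. The choice $\phi(y)=\|y\|_1$ gives the Bernoulli theorem. Both cases are known, and have separate information-theoretic proofs~\cite{Liu25,Zad26,Ber26}. Our argument makes no use of coordinates.
\end{itemize}

The bound is two-sided under a condition on one-dimensional marginals of $X$, but not for every $X$; see Corollary~\ref{cor:two-sided} and Remark~\ref{rem:scope}. Throughout, $h$ denotes differential entropy, $H$ Shannon entropy, and $I$ mutual information. A \emph{label} is a random variable with finitely many values. The symbols $\lesssim$ and $\asymp$ hide absolute constants.

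\section{Minoration of suprema of general processes}\label{sec:results}

A convex function $\phi\colon\R^d\to\R\cup\{+\infty\}$ is \emph{essentially continuous} if it is lower semicontinuous and its discontinuity set has zero $(d-1)$-dimensional Hausdorff measure. All finite convex functions qualify. We use two results of~\cite[Theorems~2 and~8]{CK15}.
\begin{enumerate}[label=(M\arabic*)]
\item If $X$ is integrable, centered, and not supported in a hyperplane, then~\eqref{eq:score} holds in law for an essentially continuous convex $\phi$. This function is unique up to translation.
\item For such $\phi$ and $X$, the variable $\phi^*(X)$ is integrable, and every convex $\psi$ with $0<\int e^{-\psi}<\infty$ satisfies
\[
\log\int e^{-\psi}\le\E\big[\psi^*(X)-\phi^*(X)\big].
\]
\end{enumerate}
We call $Y$ the \emph{noise associated with $X$}. If $X$ is supported in a proper subspace, we work in that subspace.

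For any $Y$ with a log-concave density, the functions in~\eqref{eq:cost} are even, convex, nonnegative, and lower semicontinuous. They are unchanged by translations of $Y$. Both are of order $\|\cdot\|_2^2$ near the origin and grow at least linearly at infinity, with constants depending on $Y$.

\begin{theorem}[Convex domination]\label{thm:domination}
Let $X$ be an integrable, centered random vector in $\R^d$ with associated noise $Y$. Suppose that $Z$ satisfies
\begin{equation}\label{eq:class}
\log\E e^{\ip tZ}\le\Lambda^*(t)\qquad\text{for all }t\in\R^d.
\end{equation}
Then $\E f(Z)\le\E f(200X)$ for every convex $f\colon\R^d\to\R$. In particular, $w_Z(T)\le200\,w_X(T)$ for every bounded $T$.
\end{theorem}

The proof is given in Section~\ref{sec:proof-domination}. The dual statement involves the following functional.

\begin{definition}
For a finite set $T\subset\R^d$ containing the origin, $\Gamma_Y(T)$ is the infimum of all $R>0$ for which there are probability measures $\mu$ and $(\rho_t)_{t\in T}$ on $\R^d$ with
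\begin{equation}\label{eq:majorizing}
t=R\int u\,\ud\rho_t(u)\quad\text{and}\quad
\KL{\rho_t}{\mu}+\int\Lambda^*\,\ud\rho_t\le1,\qquad\text{for all }t\in T.
\end{equation}
\end{definition}

The majorizing measure $\mu$ certifies an upper bound through the variational method discussed in~\cite[Section~5.5]{PZ26a}. Indeed, \eqref{eq:majorizing} and the Donsker--Varadhan inequality give, for all $z$,
\[
\max_{t\in T}\,\ip tz\le R\Big(1+\log\int e^{\ip uz-\Lambda^*(u)}\,\ud\mu(u)\Big).
\]
By Jensen's inequality, it follows that
\begin{equation}\label{eq:upper}
w_Z(T)\le\Gamma_Y(T)\qquad\text{for every $Z$ satisfying~\eqref{eq:class}.}
\end{equation}
If $Y$ has a log-concave density $q$, define its \emph{Wills functional} by
\[
W_Y(T)=\int_{\R^d}\sup_{t\in\conv T}q(y-t)\,\ud y .
\]
For Gaussian $Y$, this is the classical Wills functional of $\conv T/\sqrt{2\pi}$.

\begin{theorem}[Existence of majorizing measures]\label{thm:majorizing}
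Let $Y$ have a log-concave density, and let $T\subset\R^d$ be finite with $0\in T$. If $w>0$ satisfies $\log W_Y(sT)\le sw$ for all $s>0$, then $\Gamma_Y(T)\le220\,w$. In particular, for every integrable, centered $X$ with associated noise $Y$,
\[
\Gamma_Y(T)\le220\,w_X(T).
\]
\end{theorem}

The proof is given in Section~\ref{sec:proof-majorizing}. Applying~\eqref{eq:upper} to $Z=X/\kappa$ gives a matching upper bound.

\begin{corollary}\label{cor:two-sided}
Let $X$ have associated noise $Y$. Suppose that, for some $\kappa>0$, we have $\log\E e^{\ip tX}\le\Lambda^*(\kappa t)$ for all $t$. Then every finite $T$ containing the origin satisfies
\[
\frac1{220}\,\Gamma_Y(T)\le w_X(T)\le\kappa\,\Gamma_Y(T).
\]
\end{corollary}

\begin{remark}[Scope]\label{rem:scope}
The hypothesis of Corollary~\ref{cor:two-sided} is preserved, with the same $\kappa$, under invertible linear maps and products. It holds with an absolute constant for Gaussian vectors and for independent signs. It fails for a Laplace variable $X$: there $\phi(y)=e^{|y|}-|y|$ up to an additive constant, so $\Lambda^*$ is finite everywhere. In particular, we make no claim here about Lata{\l}a's minoration conjecture for log-concave $X$~\cite{Lat14}.
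\end{remark}

\subsection{McMullen's inequality and the growth of entropy}

Let $\theta$ be a random vector with finitely many values. We say that $S$ is a \emph{growth rate} for $(Y,\theta)$ if
\begin{equation}\label{eq:growth}
h(A+s\theta)\le h(Y)+sS
\end{equation}
for all $s>0$ and all finite convex combinations $A$ of copies of $Y$. The copies may be coupled arbitrarily with each other and with $\theta$. We set $h=-\infty$ for laws without a density.

\begin{lemma}\label{lem:mcmullen}
Let $Y$ have a log-concave density $e^{-\phi}$, let $T$ be finite, and let $\theta$ take values in $T$.
\begin{enumerate}[label=(\roman*)]
\item If $\log W_Y(sT)\le sw$ for all $s>0$, then $w$ is a growth rate for $(Y,\theta)$.
\item If $Y$ is associated with $X$, then $\log W_Y(sT)\le s\,w_X(T)$ for all $s>0$. Moreover, for every $a\colon T\to\R$, the number
\[
S=\E\max_{t\in T}\big\{\ip tX-a(t)\big\}+\E a(\theta)
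\]
is a growth rate for $(Y,\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define the convex function
\[
\psi(y)=\inf_\lambda\Big\{\phi\Big(y-s\sum_t\lambda_t\,t\Big)+s\sum_t\lambda_t\,a(t)\Big\},
\]
where $\lambda$ ranges over probability vectors on $T$. Since $\phi$ grows at least linearly, $0<\int e^{-\psi}<\infty$. When $a=0$, this integral equals $W_Y(sT)$.

We have $\psi(A+s\theta)\le\phi(A)+s\,a(\theta)$, and $\E\phi(A)\le\E\phi(Y)=h(Y)$ by convexity. Gibbs' inequality therefore gives
\[
h(A+s\theta)\le\E\psi(A+s\theta)+\log\int e^{-\psi}\le h(Y)+s\E a(\theta)+\log\int e^{-\psi}.
\]
Taking $a=0$ proves (i). For (ii), note that $\psi^*(x)=\phi^*(x)+s\max_t\{\ip tx-a(t)\}$ and apply (M2).
\end{proof}

For Gaussian $Y$, the first inequality in (ii) is McMullen's~\cite{McM91}. The entropy bound is a form of the variational characterization of moment measures in~\cite{San16}.

\subsection{Sudakov minoration}

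At a single scale, Lemma~\ref{lem:mcmullen} is already enough. Consider the R\'enyi divergence of order $1/2$ between translates of the noise,
\[
D(u)=-2\log\int\sqrt{q(y)\,q(y-u)}\,\ud y .
\]
For every $z$, the Cauchy--Schwarz inequality gives
\[
e^{-D(u)}\le\int q(y)e^{\ip zy}\,\ud y\int q(y-u)e^{-\ip zy}\,\ud y=e^{\Lambda(z)-\ip zu}.
\]
Hence
\begin{equation}\label{eq:renyi}
\Lambda^*(u)\le D(u).
\end{equation}

\begin{proposition}\label{prop:sudakov}
Let $X$ be integrable and centered. If $|T|=N\ge2$ and $D(t-t')\ge2\log N$ for all distinct $t,t'\in T$, then $w_X(T)\ge\log\frac{N+1}2$.
\end{proposition}

\begin{proof}
Let $q_1,\dots,q_N$ be the translates of $q$ by the points of $T$. Pointwise, we have
$\max_iq_i\ge\sum_iq_i-\sum_{i<j}\min\{q_i,q_j\}$. Also, $\int\min\{q_i,q_j\}\le\int\sqrt{q_iq_j}\le1/N$. Thus $W_Y(T)\ge(N+1)/2$, and Lemma~\ref{lem:mcmullen}(ii) applies.
\end{proof}

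We do not know whether $\Lambda^*$ can be replaced by the larger cost $D$ in the two theorems.

\section{Stability of the entropic Brunn--Minkowski inequality}

Call a law on $\R^d$ \emph{regular} if it has a finite second moment and finite differential entropy. For regular $P$ and $Q$, define the \emph{deficit}
\[
\delta(P,Q)=\sup\Big\{h\Big(\frac{7A+B}8\Big)-\frac{7h(A)+h(B)}8\Big\},
\]
where the supremum is over all couplings of $A\sim P$ and $B\sim Q$. We use the same notation for random vectors with these laws. The deficit is finite because second moments bound entropy from above. It is nonnegative by McCann's theorem that entropy is concave along quadratic Wasserstein geodesics~\cite{McC97}.

\begin{proposition}[Stability after conditioning]\label{prop:stability}
Let $Y$ and $U$ have regular laws, and let $\eps>0$. There are joint laws for $(L,Y)$ and $(L,U)$, with a common label $L$, such that
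\[
I(L;Y)+I(L;U)\le8\,\delta(Y,U)+\eps
\]
and the following holds. Let $V$ be any finitely valued random vector defined jointly with $(L,U)$. Then there is a joint law for $(L,V,Y)$, extending those of $(L,V)$ and $(L,Y)$, for which $I(V;Y\mid L)\le I(V;U\mid L)$ and
\[
\E\big\langle V,\,U-\E[U\mid L]\big\rangle\le7\,\E\big\langle V,\,Y-\E[Y\mid L]\big\rangle+\eps\max\|V\|_2 .
\]
\end{proposition}

The label $L$ is chosen before $V$. Log-concavity is not assumed.

\subsection{Pairs that cannot be improved by splitting}

A \emph{splitting} of a regular pair $(P,Q)$ is a finite family $(p_l,P_l,Q_l)$ with positive weights $p_l$, such that $P=\sum_lp_lP_l$ and $Q=\sum_lp_lQ_l$. Its two information costs are
\[
a=h(P)-\sum_lp_lh(P_l),\qquad b=h(Q)-\sum_lp_lh(Q_l).
\]
These are the mutual informations between the index and the two samples. They are finite, so all $P_l$ and $Q_l$ are regular. Define
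\begin{equation}\label{eq:envelope}
\underline\delta(P,Q)=\inf\Big\{\sum_lp_l\,\delta(P_l,Q_l)+\frac{a+b}8\Big\},
\end{equation}
where the infimum is over splittings. The trivial splitting shows that $\underline\delta\le\delta$.

Given a finitely supported law $\rho$ on $\R^d$, put
\[
R_P(x)=\sup\big\{\E\ip V{A-\E A}:\ V\sim\rho,\ A\sim P,\ I(V;A)\le x\big\},\qquad x\ge0.
\]
This function is finite and nondecreasing, and $R_P(0)=0$. The next lemma adapts~\cite[Proposition~2.2]{Zha26}.

\begin{lemma}\label{lem:resampling}
Suppose that $\delta(P,Q)-\underline\delta(P,Q)<\tau$. Let $\rho$ be finitely supported in $MB_2^d$, and let $v$ be the trace of the covariance matrix of $Q$. Then
\[
R_Q(x)\le7R_P(x)+4M\sqrt{\tau v}\qquad\text{for all }x\ge0.
\]
\end{lemma}

\begin{proof}
Translations do not affect the statement, so assume that $P$ and $Q$ are centered. Take couplings of $V\sim\rho$ with $A\sim P$ and with $B\sim Q$, such that $I(V;A)\le a$ and $I(V;B)\le b$. Their conditional laws $(P_V,Q_V)$ form a splitting. By~\eqref{eq:envelope},
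\[
\E\,\delta(P_V,Q_V)>\delta(P,Q)-\tau-\frac{a+b}8 .
\]
The inequality is strict, so we can couple $A$ and $B$ conditionally on $V$ in such a way that $W=(7A+B)/8$ satisfies
\[
h(W\mid V)\ge\frac{7h(A\mid V)+h(B\mid V)}8+\delta(P,Q)-\tau-\frac{a+b}8 .
\]
On the other hand, $h(W)\le\frac18(7h(A)+h(B))+\delta(P,Q)$. When we subtract, the deficit cancels:
\[
I(V;W)\le\frac{7a+b}8+\frac{a+b}8+\tau=a+\frac b4+\tau=:c .
\]

Draw $V'$ from the conditional law of $V$ given $W$, independently of $(A,B)$ given $W$. Then $(V',W)$ and $(V,W)$ have the same law. By data processing, $I(V';A)$ and $I(V';B)$ are at most $c$. Hence
\[
7\E\ip VA+\E\ip VB=8\E\ip{V'}W\le7R_P(c)+R_Q(c).
\]
Taking suprema over the two initial couplings gives
\begin{equation}\label{eq:increments}
R_Q(b)-R_Q(c)\le7\big(R_P(c)-R_P(a)\big).
\end{equation}

The numbers $x_j=4\tau(2^j-1)$, $j\ge0$, satisfy $x_{j+1}=x_j+x_{j+2}/4+\tau$. We may therefore apply~\eqref{eq:increments} with $(a,c,b)=(x_j,x_{j+1},x_{j+2})$. Choose $J\ge0$ with $x_J\le x\le x_{J+1}$, and sum over $0\le j<J$. This gives
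\[
R_Q(x)\le R_Q(x_{J+1})\le R_Q(4\tau)+7R_P(x_J)\le R_Q(4\tau)+7R_P(x).
\]

It remains to bound $R_Q(4\tau)$. Let $r$ be the density of a coupling of $\rho$ and $Q$ with respect to $\rho\otimes Q$, and suppose that its mutual information is at most $4\tau$. Then $\int(\sqrt r-1)^2\le4\tau$, where integrals are against $\rho\otimes Q$. The function $F(z,y)=\ip zy$ has integral zero, and both $\int F^2$ and $\int F^2r$ are at most $M^2v$. Thus
\[
\int Fr=\int F(r-1)\le\Big(\int(\sqrt r-1)^2\Big)^{1/2}\Big(2\int F^2(r+1)\Big)^{1/2}\le4M\sqrt{\tau v}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:stability}}

Let $P$ and $Q$ be the laws of $Y$ and $U$, and fix $\eta>0$. Choose a splitting $(p_l,P_l,Q_l)$ whose value in~\eqref{eq:envelope} is at most $\underline\delta(P,Q)+\eta$. Let $L$ be its index. Since deficits are nonnegative,
\[
I(L;Y)+I(L;U)=a+b\le8\,\delta(Y,U)+8\eta .
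\]
Splitting each pair $(P_l,Q_l)$ further produces a splitting of $(P,Q)$, and the information costs add. Therefore
\[
\underline\delta(P,Q)\le\frac{a+b}8+\sum_lp_l\,\underline\delta(P_l,Q_l).
\]
It follows that the numbers $\tau_l=\delta(P_l,Q_l)-\underline\delta(P_l,Q_l)+\eta$ satisfy $\sum_lp_l\tau_l\le2\eta$.

Now let $V$ be given, and put $M=\max\|V\|_2$. We may assume that $M>0$. For each $l$, apply Lemma~\ref{lem:resampling} to $(P_l,Q_l)$. Take $\tau=\tau_l$, let $\rho$ be the law of $V$ given $L=l$, and take $x=I(V;U\mid L=l)$. Choose a coupling that attains $R_{P_l}(x)$ to within $\eta M$.

These couplings define a law of $(L,V,Y)$ with $I(V;Y\mid L)\le I(V;U\mid L)$. Averaging over $l$ gives the required inequality, with an additive error of at most
\[
\eta M+4M\sum_lp_l\sqrt{\tau_lv_l}\le M\Big(\eta+4\sqrt{2\eta\,\E\|U\|_2^2}\Big).
\]
Here $v_l$ is the trace of the covariance matrix of $Q_l$. A sufficiently small $\eta$, depending only on $\eps$ and $\E\|U\|_2^2$, completes the proof.\qed

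\section{Decomposition of a prior across noise levels}

In this section $Y$ has a log-concave density, so its law is regular. For $M>0$ we use the truncated cost
\begin{equation}\label{eq:truncated}
\Lambda_M^*(u)=\max_{\|z\|_2\le M}\big\{\ip uz-\Lambda(z)\big\}=\min_{v\in\R^d}\big\{\Lambda^*(v)+M\|u-v\|_2\big\}.
\end{equation}
The two expressions agree because they are finite convex functions with the same Legendre transform. Both theorems follow from the next result.

\begin{proposition}\label{prop:decomposition}
Let $\theta$ take finitely many values, and let $S$ be a growth rate for $(Y,\theta)$. Fix $s,M,\eps>0$. On an extension of the probability space, we can write
\[
\theta=m+\sum_{k=0}^K\alpha_ku_k ,
\]
where the $u_k$ are finitely valued random vectors, the $\alpha_k$ are positive numbers, and:
\begin{enumerate}[label=(\roman*)]
\item $m=\E[\theta\mid L]$ for a label $L$ with $I(L;\theta)\le\frac98sS+\eps$;
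\item $\sum_k\alpha_k\le11/s$;
\item $\sum_k\alpha_k\big(I(u_k;\theta)+\E\Lambda_M^*(u_k)\big)\le198\,S+\eps$.
\end{enumerate}
\end{proposition}

We will use the Donsker--Varadhan inequality in the following form. If $V$ is finitely valued and $\log\E e^{\ip zB}\le\Phi(z)$ for all $z$, then every coupling of $V$ and $B$ satisfies
\begin{equation}\label{eq:dv}
\E\ip VB\le I(V;B)+\E\Phi(V).
\end{equation}

\begin{lemma}\label{lem:noise}
Let $A$ be a convex combination of copies of $Y$, defined jointly with a label $L$ and a finitely valued random vector $V$. Then
\[
\E\big\langle V,\,A-\E[A\mid L]\big\rangle\le\E\Lambda(V)+I(V;A\mid L)+2I(L;A).
\]
\end{lemma}

\begin{proof}
Let $\Phi(z)=\log\E e^{\ip z{Y-\E Y}}$, so that $\Lambda(z)=\Phi(z)+\Phi(-z)$. By convexity, $\Phi$ also bounds the log-Laplace transform of $A-\E A$.

Draw $\widetilde A$ from the law of $A$ given $L$, independently of $V$ given $L$. The left-hand side of the claim equals
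\[
\E\ip V{A-\E A}+\E\ip{-V}{\widetilde A-\E A}.
\]
Apply~\eqref{eq:dv} to each term, using $I(V;A)\le I(L;A)+I(V;A\mid L)$ and $I(V;\widetilde A)\le I(L;A)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:decomposition}}

Fix a large integer $K$, and set $s_k=8^{K-k}s$ for $0\le k\le K+1$.

\paragraph{Step 1: The deficits are summable.}
We construct vectors $U_k=A_k+s_k\theta$ with regular laws, where each $A_k$ is a convex combination of copies of $Y$. Let $A_0$ be a copy of $Y$ independent of $\theta$, so that $h(U_0)\ge h(Y)$.

Given $U_k$, put $\delta_k=\delta(Y,U_k)$. Couple a copy $Y_k$ of $Y$ with $U_k$ so that $U_{k+1}=(7Y_k+U_k)/8$ satisfies
\[
h(U_{k+1})\ge\frac{7h(Y)+h(U_k)}8+\frac89\,\delta_k .
\]
If $\delta_k=0$, McCann's coupling does this. Then $U_{k+1}=A_{k+1}+s_{k+1}\theta$ with $A_{k+1}=(7Y_k+A_k)/8$.

The ratios $e_k=(h(U_k)-h(Y))/s_k$ satisfy $e_{k+1}\ge e_k+\frac{64}9\delta_k/s_k$. We have $e_0\ge0$, and $e_{K+1}\le S$ by~\eqref{eq:growth}. Therefore
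\begin{equation}\label{eq:sum}
\sum_{k=0}^K\frac{8\delta_k}{s_k}\le\frac98\,S .
\end{equation}

\paragraph{Step 2: One label for each noise level.}
Fix $\eta>0$, and put $I_k=8\delta_k+\eta$ for $0\le k\le K$. Apply Proposition~\ref{prop:stability} to $(Y,U_k)$ with accuracy $\eta/(1+M)$. Draw the resulting label $L_k$ from its conditional law given $U_k$, independently of $(A_k,\theta)$ given $U_k$. Both $I(L_k;\theta)$ and $I(L_k;A_k)$ are then at most $I(L_k;U_k)\le I_k$.

From now on, only the law of each triple $(\theta,A_k,L_k)$ matters. We realize the pairs $(A_k,L_k)$, $0\le k\le K$, as conditionally independent given $\theta$. Set $L_{-1}=\theta$ and $I_{-1}=H(\theta)$. For $-1\le k\le K$, let $m_k=\E[\theta\mid L_k]$.

Let $k\ge0$ and $j\ne k$, and let $V$ be a function of $(L_j,L_k)$ with $\|V\|_2\le M$. We claim that
\begin{equation}\label{eq:claim}
s_k\,\E\ip V{\theta-m_k}\le8\,\E\Lambda(V)+8I_j+14I_k .
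\end{equation}
By conditional independence, both $I(V;U_k\mid L_k)$ and $I(V;A_k\mid L_k)$ are at most
\[
I(L_j;\theta,A_k\mid L_k)=I(L_j;\theta\mid L_k)\le I(L_j;\theta)\le I_j .
\]
Now write
\[
s_k(\theta-m_k)=\big(U_k-\E[U_k\mid L_k]\big)-\big(A_k-\E[A_k\mid L_k]\big).
\]
For the first term, use Proposition~\ref{prop:stability} and then Lemma~\ref{lem:noise} with $A=Y$. Its contribution to the left-hand side of~\eqref{eq:claim} is at most
\[
7\big(\E\Lambda(V)+I_j+2I(L_k;Y)\big)+\frac{\eta M}{1+M}.
\]
For the second term, use Lemma~\ref{lem:noise} with $A_k$ and $-V$. Its contribution is at most
\[
\E\Lambda(V)+I_j+2I(L_k;U_k).
\]
Since $I(L_k;Y)+I(L_k;U_k)\le8\delta_k+\eta/(1+M)$, the two bounds add up to~\eqref{eq:claim}.

\paragraph{Step 3: Increments of the posterior means.}
For $0\le k\le K$, set
\[
\alpha_k=\frac9{s_k},\qquad u_k=\frac{m_{k-1}-m_k}{\alpha_k}.
\]
Let $L=L_K$ and $m=m_K$. Since $m_{-1}=\theta$, the stated decomposition holds. Also $\sum_k\alpha_k\le72/(7s)$, which gives (ii).

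Let $V$ be a maximizer in~\eqref{eq:truncated} for $u=u_k$. It is a function of $(L_{k-1},L_k)$, and $\Lambda(V)$ is finite. We have
\[
9\,\E\ip V{u_k}=s_k\,\E\ip V{\theta-m_k}+s_k\,\E\ip{-V}{\theta-m_{k-1}} .
\]
For $k=0$ the last term vanishes. For $k\ge1$ we bound it by~\eqref{eq:claim} at level $k-1$, using $s_k=s_{k-1}/8$. In both cases,
\[
9\,\E\ip V{u_k}\le\big(8\E\Lambda(V)+8I_{k-1}+14I_k\big)+\tfrac18\big(8\E\Lambda(V)+8I_k+14I_{k-1}\big).
\]
Hence $9\,\E\Lambda_M^*(u_k)\le10I_{k-1}+15I_k$. Conditional independence also gives $I(u_k;\theta)\le I_{k-1}+I_k$. Using~\eqref{eq:sum}, we obtain
\begin{align*}
\sum_{k=0}^K\alpha_k\big(I(u_k;\theta)+\E\Lambda_M^*(u_k)\big)
&\le\sum_{k=0}^K\frac{19I_{k-1}+24I_k}{s_k}
\le\frac{19H(\theta)}{s_0}+176\sum_{k=0}^K\frac{I_k}{s_k}\\
&\le198\,S+\frac{19H(\theta)}{8^Ks}+\frac{202\,\eta}s .
\end{align*}
Finally, \eqref{eq:sum} gives $I(L_K;\theta)\le\frac98sS+\eta$. Taking $K$ large and $\eta$ small proves (i) and (iii).\qed

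\subsection{Proof of Theorem~\ref{thm:domination}}\label{sec:proof-domination}

Since $\Lambda^*(t)=O(\|t\|_2^2)$ near zero, $Z$ is integrable and centered. By monotone convergence, it suffices to treat
\[
f(x)=\max_{t\in T}\big\{\ip tx-a(t)\big\},\qquad T\text{ finite}.
\]
Let $\theta$ be a measurable choice of maximizer at $x=Z$, and let $Z'=\E[Z\mid\theta]$. Then
\[
\E f(Z)=\E\ip\theta{Z'}-\E a(\theta).
\]
The vector $Z'$ satisfies~\eqref{eq:class} by Jensen's inequality, and $\|Z'\|_2\le M$ for some $M>0$. Its log-Laplace transform is $M$-Lipschitz and at most $\Lambda^*$. By~\eqref{eq:truncated}, it is at most $\Lambda_M^*$.

Lemma~\ref{lem:mcmullen}(ii), applied with $a/198$ in place of $a$, provides a growth rate $S$ with
\[
198\,S=\E f(198X)+\E a(\theta).
\]
Apply Proposition~\ref{prop:decomposition}. Since $Z'$ is a function of $\theta$, inequality~\eqref{eq:dv} gives $\E\ip{u_k}{Z'}\le I(u_k;\theta)+\E\Lambda_M^*(u_k)$. As $Z'$ is centered, it follows that
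\[
\E\ip\theta{Z'}\le198\,S+\eps+M\,\E\|m-\E\theta\|_2 .
\]
By part (i) and Pinsker's inequality, the last term tends to zero as $s,\eps\to0$. Hence $\E f(Z)\le\E f(198X)$.

Finally, the map $\lambda\mapsto\E f(\lambda X)$ is convex and, since $X$ is centered, minimal at $0$. Thus $\E f(198X)\le\E f(200X)$.\qed

\subsection{Proof of Theorem~\ref{thm:majorizing}}\label{sec:proof-majorizing}

The case $T=\{0\}$ is trivial. Otherwise, the second assertion follows from the first and Lemma~\ref{lem:mcmullen}(ii). To prove the first, put $R=220w$.

\paragraph{Step 1: The coarsest scale.}
Let $u\in\conv T/(3w)$. Since $0\in T$,
\[
\int\max\{q(y),q(y-u)\}\,\ud y\le W_Y\big(T/(3w)\big)\le e^{1/3}<\tfrac32 .
\]
So the minimum of the two densities has integral at least $1/2$. By~\eqref{eq:renyi}, we get $\Lambda^*(u)\le D(u)\le2\log2$. Convexity then gives
\begin{equation}\label{eq:coarse}
\Lambda^*(2t/R)\le\tfrac3{110}\cdot2\log2<0.04\qquad\text{for all }t\in\conv T.
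\end{equation}

\paragraph{Step 2: A majorizing measure on average.}
Fix $M>0$, and let $\theta$ have a law $\pi$ with full support in $T$. By Lemma~\ref{lem:mcmullen}(i), we may apply Proposition~\ref{prop:decomposition} with $S=w$ and $s=1/(10w)$. Then $\sum_k\alpha_k\le R/2$.

Using independent randomness, let $u$ equal $u_k$ with probability $\alpha_k/R$, equal $2m/R$ with probability $1/2$, and equal $0$ otherwise. Then $\E[u\mid\theta]=\theta/R$. Mutual information is convex in the channel. Together with~\eqref{eq:coarse}, this gives, for small $\eps$,
\[
I(u;\theta)+\E\Lambda_M^*(u)\le\frac{198w+\eps}R+\frac12\Big(\frac9{80}+\eps+0.04\Big)\le0.98 .
\]

Let $v=v(u)$ be a minimizer in~\eqref{eq:truncated}. Let $\mu$ be the law of $v$, and let $\rho_t$ be its law given $\theta=t$. Define
\[
C_t(\mu,\rho_t)=\KL{\rho_t}\mu+\int\Lambda^*\,\ud\rho_t+M\Big\|\frac tR-\int v\,\ud\rho_t(v)\Big\|_2 .
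\]
By data processing and Jensen's inequality,
\begin{equation}\label{eq:average}
\sum_t\pi_t\,C_t(\mu,\rho_t)\le I(u;\theta)+\E\big[\Lambda^*(v)+M\|u-v\|_2\big]\le0.98 .
\end{equation}

\paragraph{Step 3: From priors to all points.}
Let $\mathcal U\subset\R^T$ consist of the vectors that dominate $(C_t(\mu,\rho_t))_{t\in T}$ coordinatewise, for some finitely supported $\mu$ and $(\rho_t)$. Each $C_t$ is jointly convex, so $\mathcal U$ is convex.

Suppose that $\mathcal U$ misses the open set $(-\infty,1)^T$. Separation then yields a probability vector $\pi'$ with $\ip{\pi'}x\ge1$ for all $x\in\mathcal U$. Vectors in $\mathcal U$ are nonnegative. So any fully supported $\pi\ge0.99\,\pi'$ satisfies $\ip\pi x\ge0.99$ on $\mathcal U$, which contradicts~\eqref{eq:average}. Thus, for every $M$, there are $\mu$ and $(\rho_t)$ with $C_t(\mu,\rho_t)<1$ for all $t$.

Let $\mathcal B\subset(\R^d)^T$ be the set of barycenter tuples of all families $(\rho_t)$ that satisfy the inequality in~\eqref{eq:majorizing} for some common $\mu$. This set is convex. Letting $M\to\infty$ shows that $(t/R)_{t\in T}$ lies in its closure.

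The origin is an interior point of $\mathcal B$. To see this, take $\mu$ uniform on the vertices of a crosspolytope on which $\Lambda^*\le1/2$, and let each $\rho_t$ be a small perturbation of $\mu$. By convexity, $(t/R')_{t\in T}\in\mathcal B$ for every $R'>R$. Hence $\Gamma_Y(T)\le R$.\qed

\section{Examples: mixed volumes, sub-Gaussian noise, and random signs}\label{sec:examples}

\subsection{A bound for the first mixed volume}

For a convex body $K\subset\R^d$ and a compact set $T$, write $V_1(K,T)$ for the mixed volume $V(K,\dots,K,\conv T)$. Thus $d\,V_1(K,T)$ is the right derivative of $\Vol(K+s\conv T)$ at $s=0$.

\begin{corollary}\label{cor:mixed}
Let $Y$ be uniform on a convex body $K\subset\R^d$. For every finite $T$ containing the origin,
\[
\Gamma_Y(T)\le220\,\frac{d\,V_1(K,T)}{\Vol(K)} .
\]
\end{corollary}

\begin{proof}
Here $W_Y(sT)=\Vol(K+s\conv T)/\Vol(K)$. By the Brunn--Minkowski inequality, its logarithm is concave in $s$, and so lies below its tangent at zero. Apply Theorem~\ref{thm:majorizing}.
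\end{proof}

\subsection{A bound by the Gaussian width}

\begin{corollary}\label{cor:subgaussian}
Let $Y$ have a log-concave density and satisfy $\log\E e^{\ip z{Y-\E Y}}\le\sigma^2\|z\|_2^2/2$ for all $z$. Let $T\subset\R^d$ be compact.
\begin{enumerate}[label=(\roman*)]
\item If $Y$ is associated with $X$, then $w_X(T)\gtrsim w(T)/\sigma$.
\item If $Y$ is uniform on a convex body $K$, then $d\,V_1(K,T)/\Vol(K)\gtrsim w(T)/\sigma$.
\end{enumerate}
\end{corollary}

\begin{proof}
We have $\Lambda^*(t)\ge\|t\|_2^2/(4\sigma^2)$, so $Z=g/(\sqrt2\sigma)$ satisfies~\eqref{eq:class}. Theorem~\ref{thm:domination} gives (i). For (ii), translation and approximation reduce to finite $T$ containing the origin. Then combine~\eqref{eq:upper} with Corollary~\ref{cor:mixed}.
\end{proof}

By Talagrand's theorem, $w(T)$ may be replaced by $\gamma_2(T)$ in both bounds. Part (i) thus has the same conclusion as the main theorem of~\cite{PZ26b}, under a hypothesis that allows $X$ to be discrete. In part (ii), Minkowski's first inequality would give a bound in terms of $\Vol(\conv T)^{1/d}$, which vanishes for lower-dimensional sets.

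\subsection{The Bernoulli theorem}

We finish by recovering the theorem of Bednorz and Lata{\l}a~\cite{BL14}. Let $X$ have independent symmetric sign coordinates. The associated noise has density $2^{-d}e^{-\|y\|_1}$. For $\|z\|_\infty\le1/2$, we have $\Lambda(z)=-2\sum_i\log(1-z_i^2)\le3\|z\|_2^2$. Therefore
\[
\Lambda^*(u)\ge\frac1{12}\sum_i\min\{u_i^2,|u_i|\}=\frac{\|u'\|_1+\|u''\|_2^2}{12},
\]
where $u'$ retains the coordinates of $u$ larger than $1$ in absolute value, and $u''=u-u'$.

Let $T\ne\{0\}$ be finite with $0\in T$. By Theorem~\ref{thm:majorizing}, the relations~\eqref{eq:majorizing} can be satisfied with some $R\le221\,w_X(T)$. Put
\[
T_1=\Big\{R\int u'\,\ud\rho_t(u):t\in T\Big\},\qquad
T_2=\Big\{R\int u''\,\ud\rho_t(u):t\in T\Big\}.
\]
Then $T\subset T_1+T_2$ and $T_1\subset12R\,B_1^d$. For each $t$, the Donsker--Varadhan inequality gives
\[
\int\ip{u''}g\,\ud\rho_t\le\KL{\rho_t}\mu+\frac12\int\|u''\|_2^2\,\ud\rho_t+\log\int e^{\ip{u''}g-\|u''\|_2^2/2}\,\ud\mu .
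\]
The first two terms sum to at most $6$. The last does not depend on $t$ and has nonpositive expectation. Hence $w(T_2)\le6R$, and
\[
\sup_{t\in T_1}\|t\|_1+w(T_2)\le18R\lesssim w_X(T),
\]
which is the Bernoulli theorem.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{BL14} W.~Bednorz and R.~Lata{\l}a. On the boundedness of Bernoulli processes. \emph{Ann.\ of Math.}, 180:1167--1203, 2014.

\bibitem{BMM26} W.~Bednorz, R.~Martynek, and R.~Meller. Sudakov minoration for unconditional log-concave vectors. arXiv:2609.31782, 2026.

\bibitem{CK15} D.~Cordero-Erausquin and B.~Klartag. Moment measures. \emph{J.\ Funct.\ Anal.}, 268:3834--3866, 2015.

\bibitem{HWW26} X.~Hu, H.~Wang, and X.~Wu. Majorizing measures for canonical processes with log-concave tails. arXiv:2609.13959, 2026.

\bibitem{Lat14} R.~Lata{\l}a. Sudakov-type minoration for log-concave vectors. \emph{Studia Math.}, 223:251--274, 2014.

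\bibitem{Liu25} J.~Liu. Simple and sharp generalization bounds via lifting. arXiv:2508.18682, 2025.

\bibitem{McC97} R.~J.~McCann. A convexity principle for interacting gases. \emph{Adv.\ Math.}, 128:153--179, 1997.

\bibitem{McM91} P.~McMullen. Inequalities between intrinsic volumes. \emph{Monatsh.\ Math.}, 111:47--53, 1991.

\bibitem{PZ26a} R.~Pathak and N.~Zhivotovskiy. Gaussian width of convex sets via integral decompositions, projections, and the distribution of intrinsic volumes. arXiv:2603.02714, 2026.

\bibitem{PZ26b} R.~Pathak and N.~Zhivotovskiy. A remark on the majorizing measures theorem for general processes. arXiv:2606.03973, 2026.

\bibitem{San16} F.~Santambrogio. Dealing with moment measures via entropy and optimal transport. \emph{J.\ Funct.\ Anal.}, 271:418--436, 2016.

\bibitem{Tal87} M.~Talagrand. Regularity of Gaussian processes. \emph{Acta Math.}, 159:99--149, 1987.

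\bibitem{Tal21} M.~Talagrand. \emph{Upper and Lower Bounds for Stochastic Processes: Decomposition Theorems}. Springer, 2021.

\bibitem{vH25} R.~van Handel. On the subgaussian comparison theorem. arXiv:2512.18588, 2025.

\bibitem{Zad26} I.~Zadik. A Bayesian proof and interpretation of Talagrand's majorizing measure theorem. arXiv:2605.30321, 2026.

\bibitem{Zha26} H.~Zhang. Weak and strong moments of log-concave measures. arXiv:2611.18867, 2026.

\bibitem{Ber26} A Bayesian proof of the Bernoulli theorem. Preprint, arXiv:2608.11031, 2026.

\bibitem{Unc26} Suprema of unconditional log-concave processes and the entropy of exponential tilts. Preprint, arXiv:2612.33733, 2026.

\bibitem{Rad26} Weak domination and convex order for Rademacher series. Preprint, arXiv:2612.36381, 2026.

\end{thebibliography}
}

\end{document}
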